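\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{esint}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RCD}{RCD}

\title[Growth of total scalar curvature]{Growth of total scalar curvature on 3-manifolds with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a complete noncompact $3$-manifold with non-negative Ricci curvature, the integral of scalar curvature over a ball of radius $r$ is $O(r^{2+\eps})$ for every $\eps>0$, and that the exponent $2$ is optimal. This determines the growth exponent in a problem of Yau in dimension three. The proof combines the splitting theorem with an estimate for the rate of collapse along the heat flow.
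\end{abstract}

\maketitle

\section{Introduction}

In this paper we find the optimal exponent for the growth of total scalar curvature on $3$-manifolds with non-negative Ricci curvature. We write $|E|$ for the volume of a set $E$.

\begin{theorem}\label{thm:main}
Let $(M^3,g)$ be a complete noncompact $3$-manifold with $\Ric_g\geq0$, and suppose that $|B_1(x_0)|\geq v>0$. Then for every $\eps>0$ and $r\geq1$,
\begin{equation}\label{eq:main}
\int_{B_r(x_0)}R_g\leq C(\eps,v)\,r^{2+\eps}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every positive function $\omega$ with $\omega(r)\to\infty$ as $r\to\infty$, there is a complete metric $g$ on $\R^3$ with $\Ric_g\geq0$ and
\[ \limsup_{r\to\infty}\frac{\omega(r)}{r^2}\int_{B_r(x_0)}R_g=\infty. \]
\end{theorem}

(We do not know whether \eqref{eq:main} holds with $\eps=0$. In dimension $n\geq4$, products with $\R^{n-3}$ show that the optimal exponent is at least $n-1$; we do not prove the matching upper bound.)

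Yau \cite[Problem 9]{Yau} asked whether $\int_{B_r}R_g=O(r^{n-2})$ on every complete $n$-manifold with $\Ric_g\geq0$. This holds under non-negative sectional curvature, by Petrunin \cite{Pet}. So does the volume bound which it would imply when $R_g\geq1$, now assuming only $\Ric_g\geq 0$: see \cite{MW,CLS} for $n=3$ and \cite{Ant,Ge,KZ} in general. However, Hao--Zhu \cite{HZ} and Xu \cite{Xu1} found $3$-manifolds on which $r^{-1}\int_{B_r}R_g$ is unbounded, and Cheng \cite{Che} gave counterexamples for $n\geq4$. This leaves the question of how fast the integral can grow. Xu \cite{Xu2} proved Yau's bound under Euclidean volume growth, and Hu--Huang--Liu \cite{HHL} proved the sharp local inequality $|B_r|\int_{B_r}R_g\leq Cr^{2n-2}$. Since volume grows at least linearly, the latter gives $\int_{B_r}R_g=O(r^3)$ for $n=3$. To our knowledge this was the best upper bound available.

We prove Theorem \ref{thm:main} by applying the inequality of \cite{HHL} on a well chosen cover of $B_r(x_0)$. The new ingredient is Proposition \ref{prop:heat}, valid in all dimensions. It says that a typical point at distance $r$ from $x_0$ is noncollapsed at scale roughly $(r^{1-n}|B_r(x_0)|)^{1/2}$. Its proof uses the entropy formula for the heat equation \cite{Ni} and the tensor of B\'erard--Besson--Gallot \cite{BBG} (cf.\ \cite{AHPT}). It is related to Han's improved Bochner inequality \cite{Han} and to the use of the heat kernel to detect collapsed directions in \cite{Ge}. To pass from typical points to all points we study the cross-section of an almost splitting along a long geodesic, a technique used in \cite{CLS}.

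\section{Proof of main result}

All manifolds are connected, complete and noncompact, with $\Ric\geq0$. We use volume doubling without comment. We also need two standard consequences of volume comparison. The first is the Calabi--Yau estimate
\begin{equation}\label{eq:CY}
|B_\rho(x)|\leq C(n)\frac{\rho}{r}|B_r(x)|\qquad(\rho\leq r),
\end{equation}
which holds in any $\RCD(0,n)$ space containing a point at distance $r$ from $x$. The second follows by contracting $B_{(1+\tau)r}(q)$ towards $q$: all $x\in B_r(q)$, outside a set of volume $n\tau|B_r(q)|$, lie on a minimizing geodesic from $q$ of length $(1+\tau)d(q,x)$.

We quote two results.

\begin{theorem}[{\cite[Theorem A]{HHL}}]\label{thm:HHL}
If $n=3$, then $|B_r(x)|\int_{B_r(x)}R_g\leq Cr^4$ for all $x$ and $r$, where $C$ is universal.
\end{theorem}

\begin{lemma}[{\cite[\S3]{CN}}]\label{lem:CN}
Let $\sigma:[0,L]\to M^n$ be a minimizing geodesic and let $s,s'\in[\tau L,(1-\tau)L]$. Then $|B_\rho(\sigma(s))|\leq C(n,\tau)|B_\rho(\sigma(s'))|$ for all $\rho>0$.
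\end{lemma}

(In \cite{CN} this is proved for $\rho\leq c(n,\tau)L$. For larger $\rho$ it follows from doubling.)

Let $H_t$ be the heat kernel and let $\mu_{q,r}$ be the probability measure with density $H_{r^2}(q,\cdot)$. Given $\gamma>0$, we measure the scale at which $x$ is noncollapsed by
\[ \rho_\lambda(x,s)=\max\{\rho\in(0,s]:|B_\rho(x)|\geq\lambda\rho^{n+\gamma}\},\qquad I_\lambda(q,r,s)=\int\log\rho_\lambda(x,s)\,d\mu_{q,r}(x). \]
Our key tool is the following estimate, proved in Appendix \ref{app}.

\begin{proposition}\label{prop:heat}
For $\eps\in(0,1)$ there are $\gamma\in(0,\eps]$, $\lambda_0\in(0,1)$ and $C$, depending only on $n$ and $\eps$, with the following property. Let $q\in M^n$ and $0<r_0\leq r_1$, and set $S=\log(r_1/r_0)$ and $Q=\log(|B_{r_1}(q)|/|B_{r_0}(q)|)$.
\begin{enumerate}
\item If $\lambda r_1^\gamma\leq\lambda_0$, then $I_\lambda(q,r_1,r_1)-I_\lambda(q,r_0,r_0)\geq\frac12Q-(\frac{n-1}2+\eps)S-C$.
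\item If $\lambda r_0^\gamma\leq\lambda_0$, then $I_\lambda(q,r_1,r_0)-I_\lambda(q,r_0,r_0)\leq\frac12Q+(\frac12+\eps)S+C$.
\end{enumerate}
\end{proposition}

For the rest of this section $n=3$. By Theorem \ref{thm:HHL}, a ball with $|B_\rho|\geq W\rho^2$ satisfies $\int_{B_\rho}R_g\leq C|B_\rho|/W^2$. The next lemma produces many such balls from one.

\begin{lemma}\label{lem:tube}
Let $\eps,\tau\in(0,\frac12)$, let $\sigma:[0,L]\to M$ be minimizing, and put $J=[\tau L,(1-\tau)L]$. Suppose that $|B_\rho(\sigma(s_0))|\geq W\rho^2$ for some $s_0\in J$ and $\rho\leq L/\tau$. Let $x$ satisfy $d(x,\sigma)=d(x,\sigma(s))\leq L/\tau$ with $s\in J$, and let $D=\max\{\rho,d(x,\sigma)\}$. Then
\[ |B_D(\sigma(s))|\geq c(\eps,\tau)(\rho/D)^\eps WD^2. \]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:CN} we may take $s_0=s$. It suffices to find $K(\eps)>2$ and $\zeta(\eps)>0$ such that
\[ |B_{Kt}(\sigma(s))|\geq K^{2-\eps}|B_t(\sigma(s))|\quad\text{whenever }Kt\leq d(x,\sigma)\text{ and }t\leq\zeta\tau L, \]
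since we can then iterate from $t=\rho$ until $t$ is comparable to $D$.

Fix $K$, and suppose that this fails along a sequence with $\zeta\to0$. Rescale so that $t=1$ and pass to a pointed measured limit based at $\sigma(s)$. The geodesics converge to a line, so the limit splits as a metric measure space $\R\times Y$ \cite{CC,Gig}. The segment from $\sigma(s)$ to $x$ gives a point of $Y$ at distance $K$ from the base point. By \eqref{eq:CY} in $Y$, the limit measure satisfies
\[ \mathfrak m(B_K)\geq K\mathfrak m_Y(B_{K/2})\geq cK^2\mathfrak m_Y(B_1)\geq\tfrac c2K^2\mathfrak m(B_1), \]
with $c$ universal. This is a contradiction for $K=K(\eps)$ large.
\end{proof}

\begin{definition}
A ball $B_y(z)$ is \emph{$(\delta,\rho_0,W)$-thick} if there is $E\subset B_{y/\delta}(z)$ with $|E|\geq\delta|B_y(z)|$ such that each $x\in E$ satisfies $|B_\rho(x)|\geq W\rho^2$ for some $\rho\in[\rho_0,y]$. A point $z'$ is a \emph{$\xi$-tip at scale $y$} if $d(x,\sigma(d(z',x)))\leq\xi y$ for every ray $\sigma$ from $z'$ and every $x\in B_{y/\xi}(z')$.
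\end{definition}

\begin{lemma}\label{lem:main}
For $\eps,\delta,\xi\in(0,\frac12)$ there is $C$ such that every $(\delta,\rho_0,W)$-thick ball $B_y(z)$ satisfies
\begin{equation}\label{eq:cost}
\int_{B_y(z)\setminus B'}R_g\leq C(y/\rho_0)^{2\eps}\frac{|B_y(z)|}{W^2}.
\end{equation}
Here either $B'=\emptyset$, or $B'=B_{y/4}(z')$ for a $\xi$-tip $z'\in B_{2y}(z)$ at scale $y$. Moreover, unless $B_{3y}(z)$ is within Gromov--Hausdorff distance $y/100$ of an interval,
\begin{equation}\label{eq:fat}
|B_y(z)|\geq C^{-1}(\rho_0/y)^\eps Wy^2.
\end{equation}
\end{lemma}

\begin{proof}
Take $y=1$ and suppose that the lemma fails for balls $B_1(z_i)\subset M_i$ with $C=i$. Pass to a pointed limit $(X,z)$, which is a noncompact $\RCD(0,3)$ space. Given points $q_i^1,q_i^2$ at bounded distance from $z_i$, the two volume estimates at the start of this section give $\tau>0$, independent of $i$, and $x_i\in E_i$ with the following property. For $k=1,2$ we have $d(q_i^k,x_i)\geq\tau$, and $x_i$ lies on a minimizing geodesic $\sigma_i^k$ from $q_i^k$ of length $(1+\tau)d(q_i^k,x_i)$. We may then apply Lemma \ref{lem:tube} to $\sigma_i^k$ with $\sigma_i^k(s_0)=x_i$, decreasing its parameter $\tau$ as needed.

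Suppose first that $X$ is neither a line nor a half-line. Take $q_i^1=q_i^2=z_i$. By \cite{KL}, no open subset of $X$ is isometric to an interval. Hence there are points off the limit of $\sigma_i^1$ arbitrarily close to its midpoint. Applying Lemma \ref{lem:tube} to approximations of one such point, we get \eqref{eq:fat} with a constant independent of $i$. Theorem \ref{thm:HHL} then gives \eqref{eq:cost} with $B'=\emptyset$, a contradiction.

Otherwise $X=\R$ or $X=[0,\infty)$, and only \eqref{eq:cost} needs proof. Choose $q_i^k\to q^k$, where $q^2=z+2/\delta$ and $q^1=\max\{z-2/\delta,\inf X\}$. The interiors of the two limit geodesics cover $(q^1,q^2)$. If $z-q^1>1$, put $B'=\emptyset$. If not, then $q^1$ is the endpoint of $X$, so $q_i^1$ is a $\xi$-tip for large $i$, and we put $B'=B_{1/4}(q_i^1)$.

In both cases every $x\in B_1(z_i)\setminus B'$ is at distance $o(1)$ from some $\sigma_i^k$, with a nearest point $x'$ that stays a definite distance from the ends of $\sigma_i^k$. Lemma \ref{lem:tube} gives $D\in[\rho_0,1]$ with $x\in B_{2D}(x')$ and $|B_D(x')|\geq c\rho_0^\eps WD^2$. By Theorem \ref{thm:HHL},
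\[ \int_{B_{10D}(x')}R_g\leq C\rho_0^{-2\eps}W^{-2}|B_{2D}(x')|. \]
Summing over a disjoint Vitali subfamily of the balls $B_{2D}(x')$ gives \eqref{eq:cost} with a constant independent of $i$. This is again a contradiction.
\end{proof}

The balls $B'$ require a separate argument when they lie far from $x_0$. This is where we use the second part of Proposition \ref{prop:heat}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $r\geq2$ and that $\eps$ is small. Take $\gamma,\lambda_0$ from Proposition \ref{prop:heat}. We write $a\lesssim b$ if $a\leq C(\eps,v)r^{C_0\eps}b$ with $C_0$ universal. It suffices to prove $\int_{B_r(x_0)}R_g\lesssim r^2$. We call a ball \emph{$W$-thick} if it is $(\delta,\rho_0,W')$-thick with $\delta=\delta(\eps)$, $\rho_0\gtrsim r^{-2}$ and $W'\gtrsim W$. If its radius is at most $r$, the right side of \eqref{eq:cost} is then $\lesssim|B_y(z)|/W^2$.

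\medskip\noindent\emph{Claim 1}. If $1\leq y\leq r$ and $I_\lambda(z,y,y)\geq\log\rho_*$ with $\rho_*\gtrsim r^{-2}$, then $B_y(z)$ is $\lambda\rho_*$-thick.
\begin{proof}
Write $\rho=\rho_\lambda(x,y)$. The function $\log(r/\rho)$ is non-negative, with mean less than $b=1+\log(r/\rho_*)$. It is therefore at most $(1+\eps)b$ on a set of $\mu_{z,y}$-measure at least $\eps/2$. On this set $\rho\gtrsim\rho_*$, and so $|B_\rho(x)|\geq\lambda\rho^{3+\gamma}\gtrsim\lambda\rho_*\rho^2$. By the Gaussian upper bound \eqref{eq:gauss}, the part of this set in $B_{y/\delta}(z)$ has volume at least $\delta|B_y(z)|$, for some $\delta=\delta(\eps)$.
\end{proof}

\noindent\emph{Claim 2}. If $1\leq y\leq r$ and $d(z,x_0)\leq y$, then $B_y(z)$ is $y^{-1}|B_y(z)|^{1/2}$-thick.
\begin{proof}
By doubling we may take $z=x_0$. Volume comparison shows that, for $\lambda\leq1$,
\begin{equation}\label{eq:crude}
\rho_\lambda(x,s)^\gamma\geq\min\{s^\gamma,\ v(1+s+d(x,x_0))^{-3}\}.
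\end{equation}
Let $\lambda=\lambda_0r^{-\gamma}$. Then $I_\lambda(x_0,1,1)\geq-C(\eps,v)$, and Proposition \ref{prop:heat}(1) gives
\[ I_\lambda(x_0,y,y)\geq\log\big(y^{-1}|B_y(x_0)|^{1/2}\big)-\eps\log r-C. \]
Now apply Claim 1.
\end{proof}

Let $\beta\in(0,\frac14)$ be a small constant depending only on $\eps$, to be fixed in Claim 4, and let $\xi=\beta/10$. Put $y_j=4^{-j}r$ and $z_0=x_0$. Whenever $B_{y_j}(z_j)$ is known to be thick, we apply Lemma \ref{lem:main} to it. We stop if $B'=\emptyset$, and otherwise set $z_{j+1}=z'$, so that $B'=B_{y_{j+1}}(z_{j+1})$.

As long as $d(z_j,x_0)\leq y_j$ and $y_j\geq1$, Claim 2 applies, and the integral in \eqref{eq:cost} is $\lesssim y_j^2$. If $d(z_j,x_0)\leq y_j<1$, we stop, since $\int_{B_2(x_0)}R_g\leq C/v$. There are $O(\log r)$ steps, so we are done unless there is a first index $k$ with $d(z_k,x_0)>y_k$.

Set $\ell=y_{k-1}\geq1$. Then $z_k$ is a $\xi$-tip at scale $\ell$, we have $\ell/4<d(z_k,x_0)\leq3\ell$, and all later centers lie in $B_\ell(z_k)$. Let $\sigma$ be a ray from $z_k$, restricted to $[0,2\ell/\beta]$, and let
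\[ \mathcal U=\{x:\beta\ell\leq d(z_k,x)\leq\ell/\beta\},\qquad D=\max\big\{1,\max_{\mathcal U}d(\cdot,\sigma)\big\},\qquad\Psi=\frac{|B_D(\sigma(\ell))|}{D^2}. \]
Note that $x_0\in\mathcal U$ and $D\leq\ell$. The nearest points on $\sigma$ to points of $\mathcal U$ are at distance at least $\beta\ell/2$ from its ends. Thus Lemmas \ref{lem:CN} and \ref{lem:tube} apply there, with $\tau=\beta^2/4$.

\medskip\noindent\emph{Claim 3}. We have $\Psi\gtrsim1$ and $C^{-1}\ell D\Psi\leq|B_\ell(z_k)|\leq C\ell D\Psi$, where $C=C(\eps)$.
\begin{proof}
Let $\sigma(s_0)$ be a nearest point to $x_0$ and let $D_0=\max\{1,d(x_0,\sigma)\}$. We first show that $|B_{D_0}(x_0)|\gtrsim D_0^2$. This is clear if $D_0=1$. Otherwise, the four points $x_0$, $\sigma(s_0)$, $\sigma(s_0\pm D_0)$ prevent $B_{3D_0}(x_0)$ from being $D_0/100$-close to an interval. Then \eqref{eq:fat} and Claim 2 give $|B_{D_0}(x_0)|\gtrsim D_0|B_{D_0}(x_0)|^{1/2}$, as required.

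It follows that $|B_{2D_0}(\sigma(s_0))|\gtrsim D_0^2$. Apply Lemma \ref{lem:tube} with $\rho=2D_0$ to a point of $\mathcal U$ farthest from $\sigma$. The resulting radius lies in $[D,2D]$, so Lemma \ref{lem:CN} gives $\Psi\gtrsim1$.

Finally, $\mathcal U$ contains $B_{\ell/2}(\sigma(\ell))$ and is covered by $C\ell/D$ balls of radius $3D$ centered on $\sigma$, away from its ends. There are also at least $c\ell/D$ disjoint balls of radius $D$ centered there. All of these balls have volume comparable to $\Psi D^2$ by Lemma \ref{lem:CN}, which proves the second assertion.
\end{proof}

\noindent\emph{Claim 4}. If $z\in B_\ell(z_k)$ and $2D\leq y\leq\ell$, then $B_y(z)$ is $W$-thick for some $W$ with $|B_y(z)|/W^2\lesssim r^2$.
\begin{proof}
By Lemma \ref{lem:CN}, $|B_{2D}(x)|\geq c\Psi D^2$ for all $x\in\mathcal U$. Also $\Psi\leq CD$. Hence $\lambda=c'r^{-\gamma}\Psi/D$, with $c'=c'(\eps)$ small, satisfies $\lambda y^\gamma\leq\lambda_0$ and $\rho_\lambda(\cdot,y)\geq D$ on $\mathcal U$.

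By \eqref{eq:CY} and \eqref{eq:gauss}, $\mu_{z,\ell}(M\setminus\mathcal U)\leq C\beta$ with $C$ universal. Using \eqref{eq:crude} and Cauchy--Schwarz on $M\setminus\mathcal U$, we find
\[ I_\lambda(z,\ell,y)\geq\log D-C\gamma^{-1}\beta^{1/2}\log r-C(\eps,v). \]
Fix $\beta$ so that the coefficient of $\log r$ is at most $\eps$. Proposition \ref{prop:heat}(2) now gives $I_\lambda(z,y,y)\geq\log\rho_*$, where
\[ \rho_*\gtrsim D\left(\frac{y|B_y(z)|}{\ell|B_\ell(z)|}\right)^{1/2}\geq r^{-2}. \]
By Claim 1 we can take $W=\lambda\rho_*$. Then Claim 3 yields
\[ \frac{|B_y(z)|}{W^2}\lesssim\frac{\ell|B_\ell(z)|}{y\Psi^2}\lesssim\frac{\ell^2D}{y\Psi}\lesssim r^2.\qedhere \]
\end{proof}

We can therefore continue the construction for $j\geq k$ as long as $y_j\geq2D$, and each step contributes $\lesssim r^2$. If we reach $y_j<2D$, then Theorem \ref{thm:HHL}, volume comparison and Claim 3 give
\[ \int_{B_{2D}(z_j)}R_g\leq\frac{CD^4}{|B_{2D}(z_j)|}\leq\frac{CD\ell^3}{|B_{2\ell}(z_j)|}\lesssim r^2. \]
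Since $D\geq1$, there are $O(\log r)$ steps in total. This completes the proof.
\end{proof}

\section{Sharpness of main result}

We now prove Theorem \ref{thm:sharp}. We build a convex hypersurface with long, nearly conical edges of small angle, and then stretch the metric along these edges. Stretching of an axis under a lower Ricci bound also appears in \cite[Theorem E]{HHL}.

Consider $g=dy^2+h(x,y)^2dx^2+\phi(y)^2d\theta^2$, and let primes denote $\partial_y$. The Ricci tensor is diagonal, with eigenvalues
\begin{equation}\label{eq:ricci}
-\frac{\phi h''+h\phi''}{\phi h},\qquad-\frac{(\phi h')'}{\phi h},\qquad-\frac{(h\phi')'}{\phi h}.
\end{equation}
For fixed $\phi$, the condition $\Ric_g\geq0$ is thus linear in $h>0$ and involves no $x$-derivatives. When it holds,
\begin{equation}\label{eq:mass}
R_g\,\phi h=-2(\phi h')'-2h\phi''\geq-2h\phi''.
\end{equation}

\smallskip\noindent\emph{The local model}. Fix $0<\psi\leq\frac14$ and $0<\kappa\leq\psi/8$. Choose a smooth nondecreasing $Q:\R\to[\psi^2/4,1)$ that is concave on $[0,\infty)$, equals $\psi^2(1+\kappa s)$ on $[0,1]$, and equals $1-ce^{-2s}$ for large $s$. Set $P=\sqrt Q$. Define $\phi(y)$ and $Y(y)$, both vanishing at $y=0$, by
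\[ \phi'=P,\qquad Y'=\sqrt{1-P^2},\qquad s=-\log\phi. \]
Near $y=0$, the function $\phi$ is smooth and odd with $\phi'(0)=1$, while $P$ and $Y$ are smooth and even. Write $Y=\mathfrak h(\phi)$. Then $w\mapsto\mathfrak h(|w|)$ is smooth and convex on $\R^2$, and $\mathfrak h(\phi)\leq2\phi/\psi$. On $\{\phi\leq2\}$, the function $h_0=1-\kappa Y\geq\frac12$ is nonincreasing and concave in $y$, so it makes \eqref{eq:ricci} non-negative.

Let $\chi(s)$ be smooth, equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$, with $0\leq\chi_s\leq2$. Put
\[ \mu=\frac{\chi Q_s}{24\psi},\qquad h_1=h_0+u,\qquad u(s)=\int_{-\infty}^s\frac\mu P. \]
Then $\phi u'=-\mu$ and $\partial_y=-(P/\phi)\partial_s$. For $s\geq1$ we have $u=\mathrm{const}+P/(12\psi)$. Hence $h_1$ is smooth and even at $y=0$. Since $P\leq2\psi$ on $[0,1]$, we also get $h_1\geq P/(12\psi)$ for $s\geq1$.

We check that $h_1$ makes \eqref{eq:ricci} non-negative. The third expression is non-negative because $h_1'\leq0$ and $\phi''\leq0$. For the first two it suffices that
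\[ \mu+\mu_s\leq h_1P_s,\qquad\mu_s\leq\kappa\phi\sqrt{1-P^2}. \]
For $s\geq1$ these follow from $\mu_s\leq0$ and $h_1P_s\geq Q_s/(24\psi)=\mu$. On $[0,1]$ they follow from $\mu\leq\psi\kappa/24$, $\mu_s\leq\psi\kappa/12$ and $h_1P_s\geq\psi\kappa/8$.

By linearity, $h=h_0+\vartheta(x)u$ gives $\Ric_g\geq0$ for every smooth cutoff $0\leq\vartheta\leq1$. If $\vartheta=1$ on an interval of length $L$, then \eqref{eq:mass} gives
\begin{equation}\label{eq:gain}
\int R_g\geq4\pi L\int_{1/2}^1\frac{P}{12\psi}\,dP=\frac{\pi L}{8\psi}.
\end{equation}

\smallskip\noindent\emph{The global construction}. We work in $\{(\zeta,w)\in\R^2\times\R^2:|w|<4\}$. Let $\max_j$ be a smooth convex nondecreasing function of two variables that lies between $\max$ and $\max+2^{-j}$, and equals $\max$ when its arguments differ by at least $1$. Start with $G^0=\max_0(|w|^2-9,-\zeta_2-1)$.

Given $G^{j-1}$, choose $r_j$ very large, and put $a_j=1-2^{-j}$ and $\psi_j=100\cdot2^j/r_j$. For $\kappa_j\leq1/r_j$ small enough there is a smooth convex $f_j:\R\to\R$ such that:
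\begin{itemize}
\item $f_j(t)=a_jt-2^{-j}r_j$ for $t\leq3r_j$, and $f_j'\leq a_j+2^{-j-2}$ everywhere;
\item its graph has curvature at most $\kappa_j$, with equality over $[4r_j,8r_j]$.
\end{itemize}
Let $N_j(\zeta)$ be the signed distance to this graph, negative above it. It is convex, and smooth where $N_j>-1/\kappa_j$. We make it smooth everywhere by composing with a smooth convex nondecreasing function that is the identity on $[-1/(2\kappa_j),\infty)$ and constant on $(-\infty,-3/(4\kappa_j)]$. With $\mathfrak h_j$ the profile for $(\psi_j,\kappa_j)$, set
\[ G_j=N_j(\zeta)+\mathfrak h_j(|w|),\qquad G^j={\max}_j(G^{j-1},G_j). \]

On any bounded set fixed in advance, $G_j\leq-2^{-j-1}r_j$ once $r_j$ is large. We may therefore assume that $G^j=G^{j-1}$ on $\{|\zeta|\leq j+100r_{j-1}\}$, where $r_0=1$. The limit $G$ is smooth and convex, $G(0)<0$, and $\{G\leq0\}$ is a closed unbounded convex set containing no line. So $M=\{G=0\}$ is a complete hypersurface with non-negative sectional curvature, diffeomorphic to $\R^3$.

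Let $F_j$ be the set of $(\zeta,w)$ with $|w|\leq2$ for which $\zeta$ lies at normal distance $\mathfrak h_j(|w|)$ above the arc of $f_j$ over $[5r_j,7r_j]$. On $F_j$ we have $\zeta_1\geq4r_j$. For $i<j$ and $t\geq0$ we have $f_i(t)\leq(a_j-2^{-j-1})t$, so $\zeta_2-f_i(\zeta_1)\geq2^{-j}r_j$ on $F_j$. Hence $G^{j-1}\leq-3$ there if $r_j$ is large, and $G=G_j$ near $F_j$. Thus $F_j\subset M$. Its induced metric is the local model with $h=h_0$, where $x$ is arclength along the arc.

On each $F_j$, replace $h_0$ by $h_0+\vartheta u$, where $\vartheta$ has compact support and equals $1$ on an interval of length $r_j$. The new metric is smooth and has $\Ric\geq0$. It is complete, since it dominates the old one.

Take $x_0$ on the convex plane curve $M\cap\{w=0\}$. We can reach any point of $F_j$ by following this curve to an end of $F_j$, then a $y$-line to $\{\phi=2\}$, where the metric is unchanged, then this level set, and finally another $y$-line. This path has length at most $Cr_j$, with $C$ universal, provided $r_j$ is large compared with the earlier modifications. By \eqref{eq:gain},
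\[ \int_{B_{Cr_j}(x_0)}R_g\geq c\,2^{-j}r_j^2. \]
Choosing $r_j$ so large that $\omega\geq4^j$ on $[r_j,\infty)$ proves Theorem \ref{thm:sharp}. \qed

\appendix

\section{Collapsing along the heat flow}\label{app}

Here we prove Proposition \ref{prop:heat}. The dimension $n$ is arbitrary, and $C$ depends only on $n$ unless stated otherwise. With $d=d(x,z)$, we have the standard estimates \cite{LY,Gri,Kot}
\begin{equation}\label{eq:gauss}
\begin{gathered}
H_t(x,z)\geq\frac{e^{-d^2/3t}}{C|B_{\sqrt t}(z)|},\qquad|\nabla\log H_t|\leq C\Big(\frac1{\sqrt t}+\frac dt\Big),\\
H_t+\sqrt t|\nabla H_t|+t|\partial_tH_t|\leq C\,\mathcal G_t(x,z),\qquad\mathcal G_t(x,z):=\frac{e^{-d^2/5t}}{|B_{\sqrt t}(z)|}.
\end{gathered}
\end{equation}

Fix $q\in M$. For $T>0$ write $H_T(q,\cdot)=e^{-f}$ and $\mu=\mu_{q,\sqrt T}$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. Set
\[ X=2T\nabla f,\qquad A=2T\nabla^2f,\qquad c(T)=2T\|\nabla f\|^2. \]
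Then $0\leq c\leq C$ and $c=2T\partial_T\int f\,d\mu$. By \eqref{eq:gauss}, $\int f\,d\mu=\log|B_{\sqrt T}(q)|+O(1)$. As in \cite{Ni}, we integrate the identity
\[ (\partial_T-\Delta)(|\nabla f|^2e^{-f})=-2(|\nabla^2f|^2+\Ric(\nabla f,\nabla f))e^{-f}, \]
using the cutoffs of \cite{CC}, to get $\|A\|^2\leq c-Tc'$ in the sense of distributions. For almost every $T$, integration by parts gives $c=\int\tr A\,d\mu$. In the notation of Proposition \ref{prop:heat}, we conclude that
\begin{equation}\label{eq:entropy}
\int_{r_0^2}^{r_1^2}\!\!\int\tr A\,d\mu\,\frac{dT}{2T}=Q+O(1),\qquad\int_{r_0^2}^{r_1^2}\|A\|^2\frac{dT}{2T}\leq Q+C\leq nS+C.
\end{equation}

Next we replace $\log\rho_\lambda$ by a regularized version. Let $p_t(x)=H_t(x,x)$ and
\[ u=\log\big((4\pi t)^{n/2}p_t\big),\qquad m=2t\partial_tu,\qquad U=u+\log(\lambda t^{\gamma/2}). \]
The Li--Yau inequality and the monotonicity of $p_t$ give $0\leq m\leq n$. By \eqref{eq:gauss}, $|\nabla u|\leq C/\sqrt t$ and $u=\log(t^{n/2}/|B_{\sqrt t}(x)|)+O(1)$. For $\eta\in(0,1)$, let $h:\R\to(0,1)$ satisfy $h(-\infty)=1$ and $h'(a)=-\frac\eta2e^{-\eta|a|}$. Define
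\[ w(x,t)=-h'(U(x,t)),\qquad F_{t_1}(x)=\log\sqrt{t_1}-\int_0^{t_1}\big(1-h(U(x,t))\big)\frac{dt}{2t}. \]
Since $2t\partial_tU=m+\gamma\geq\gamma$, we have
\begin{gather}
|F_{t_1}(x)-\log\rho_\lambda(x,\sqrt{t_1})|\leq C(n,\gamma,\eta),\label{eq:compare}\\
\theta(x):=\int_0^{t_1}(m+\gamma)\,w\,\frac{dt}{2t}\leq1,\qquad N(x):=\int_0^{t_1}w\,\frac{dt}{2t}\leq\frac1\gamma.\label{eq:theta}
\end{gather}
The weight $w$ is small and varies slowly:
\begin{equation}\label{eq:slow}
w\leq\eta,\qquad\sqrt t|\nabla\log w|+t|\partial_t\log w|\leq C\eta.
\end{equation}

We first express the derivative of $u$ along $X$ in terms of $A$. Below, $H_\sigma$ means $H_\sigma(x,z)$, derivatives are taken in $z$, and $\odot$ is the symmetrized tensor product. Define tensors at $z$ by
\begin{gather*}
\mathcal K_t(x,z)=H_{t/2}^2\,g+2\int_0^{t/2}\Big[\big(\langle\nabla H_\sigma,\nabla H_{t-\sigma}\rangle+H_\sigma\Delta H_{t-\sigma}\big)g-2\,dH_\sigma\odot dH_{t-\sigma}\Big]d\sigma,\\
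\mathcal B(z,t)=\int\frac{e^{-f(x)}w(x,t)}{e^{-f(z)}w(z,t)}\,\frac{\mathcal K_t(x,z)}{p_t(x)}\,dx.
\end{gather*}

\begin{lemma}\label{lem:variation}
There is $c_0(n)\in(0,1)$ such that $|\mathcal B(z,t)|\leq Ce^{d(q,z)^2/100T}$ for $t\leq c_0T$. If in addition $\|A\|<\infty$, then
\[ 2T\partial_T\int h(U(\cdot,t))\,d\mu=\int\langle A,\mathcal B(\cdot,t)\rangle\,w(\cdot,t)\,d\mu. \]
\end{lemma}

\begin{proof}
By \eqref{eq:gauss},
\begin{equation}\label{eq:kernel}
\frac{|\mathcal K_t(x,z)|}{p_t(x)}\leq C\mathcal G_t(x,z)+C\int_0^{t/2}\frac{\mathcal G_\sigma(x,z)}{\sqrt{\sigma t}}\,d\sigma.
\end{equation}
By \eqref{eq:gauss} and \eqref{eq:slow}, the first quotient in the definition of $\mathcal B$ is at most
\[ C\exp\big(d(x,z)^2/10t+d(q,z)^2/100T\big) \]
if $c_0$ is small. This proves the bound for $\mathcal B$.

Let $Z$ be a compactly supported vector field and let $A_Z=\frac12\mathcal L_Zg$. If $\varphi$ solves the heat equation, the formula for the first variation of the Laplacian gives
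\[ (\partial_\tau-\Delta)(Z\varphi)=-\dv\big((2A_Z-(\tr A_Z)g)\nabla\varphi\big)-(\tr A_Z)\Delta\varphi. \]
Apply Duhamel's formula on $0\leq\tau\leq t/2$ to $\varphi=H_{t/2+\tau}(x,\cdot)$, and evaluate at $x$. The final value is $\frac12Zp_t(x)$. The initial value contributes $\int H_{t/2}\,ZH_{t/2}=-\frac12\int(\tr A_Z)H_{t/2}^2$. Hence
\[ -Zp_t(x)=\int\langle A_Z(z),\mathcal K_t(x,z)\rangle\,dz. \]
Integrating against $(w/p_t)\,d\mu$, we obtain $\int Z(h(U))\,d\mu=\int\langle A_Z,\mathcal B\rangle w\,d\mu$. Since $X$ grows at most linearly and $A,\mathcal B\in L^2(\mu)$, we may cut off $X$ and pass to the limit to get the same identity for $Z=X$. Finally, the heat equation gives $2T\partial_T\int h(U)\,d\mu=\int X(h(U))\,d\mu$.
\end{proof}

At most points and scales, $\mathcal B$ is close to the projection onto the collapsed directions. To make this precise, let $E(z,t)$ be the distance from $\mathcal B(z,t)$ to the convex set $\{B\geq0:\tr B=m(z,t)\}$. Let $M_{x,t}$ denote the pointed space $(M,d/\sqrt t,x)$, with its volume normalized so that the unit ball has measure one.

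\begin{lemma}\label{lem:euclid}
Consider a sequence of the above data with $\eta\to0$, $t/T\to0$ and $d(q,x)/\sqrt T$ bounded. Suppose that $M_{x,t}\to\R^k$ in the pointed measured Gromov--Hausdorff sense. Then $\fint_{B_{\sqrt t}(x)}E(\cdot,t)^2\to0$ and $m(x,t)\to n-k$. If $k=n$, then $u(x,t)\to0$.
\end{lemma}

\begin{proof}
Rescale so that $t=1$. The normalized heat kernels converge locally uniformly to the Euclidean one \cite{AHT}. Since $p_t$ is convex in $t$, it follows that $\partial_t\log p_t\to-k/2$ and $m\to n-k$ uniformly on $B_1(x)$. If $k=n$, volume convergence \cite{Col} gives $u\to0$.

The ratios of the values of $e^{-f}$, $w$ and $p_1$ at points within bounded distance of $x$ tend to $1$. So by \eqref{eq:kernel} and the semigroup property, uniformly for $z\in B_1(x)$,
\[ \mathcal B(z,1)+o(1)=\frac1{p_1(z)}\int\mathcal K_1(y,z)\,dy=\Big(1+\tfrac12\tr\mathcal T+\partial_t\log p_t\Big)g-\mathcal T, \]
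where
\[ \mathcal T(z)=\frac2{p_1(z)}\int dH_{1/2}(y,z)\otimes dH_{1/2}(y,z)\,dy. \]

By \cite{CC} there are uniformly Lipschitz harmonic maps $b:B_4(x)\to\R^k$ that converge to the identity and whose Gram matrices converge to $\mathrm{Id}$ in mean square. Let $\Gamma$ be the normalized Euclidean heat kernel at time $\frac12$. If $y\to y_\infty\in\R^k$, the difference between the normalized kernel $H_{1/2}(y,\cdot)$ and $\Gamma(b-y_\infty)$ tends to zero uniformly on $B_3(x)$ and has bounded Laplacian. Integrating by parts, we see that its gradient tends to zero in mean square on $B_1(x)$.

Now integrate in $y$, using \eqref{eq:gauss} for the tails. We find that $\mathcal T-\sum_adb^a\otimes db^a\to0$ in mean square on $B_1(x)$. Thus $\mathcal T$ is close to an orthogonal projection of rank $k$, and $\mathcal B$ is close to the complementary projection, which has trace $n-k$.
\end{proof}

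For $t_1\leq c_0T$, define a measure on $M\times(0,t_1]$ by $d\nu=w\,d\mu\,dt/2t$. Its mass is $\int N\,d\mu\leq1/\gamma$.

\begin{lemma}\label{lem:most}
Given $\gamma,\alpha\in(0,1)$, there is $\eta=\eta(n,\gamma,\alpha)$ such that
\[ \int E^2\,d\nu\leq\alpha,\qquad\nu\{u\geq1,\ m<\tfrac12\}\leq\alpha. \]
\end{lemma}

\begin{proof}
We show that both quantities tend to zero along any sequence of data with $\eta_i\to0$. Take $T=1$. By \eqref{eq:gauss}, \eqref{eq:theta} and Lemma \ref{lem:variation}, the integral of $1+E^2$ over $\{d(q,x)>\Lambda\}$ tends to zero as $\Lambda\to\infty$, uniformly in $i$. On $\{d(q,x)\leq\Lambda\}$ the function $E$ is bounded. Since $w\leq\eta_i$, we can choose $\tau_i\to0$ with $\nu_i\{t\geq\tau_i\}\to0$.

Let $\Omega_\Lambda=\{d(q,x)\leq\Lambda,\ t\leq\tau_i\}$. For large $i$ and $(x,t)\in\Omega_\Lambda$, each of $e^{-f}$, $w$ and $|B_{\sqrt t}(\cdot)|$ varies by at most a factor $C$ on $B_{\sqrt t}(x)$. So by Fubini's theorem, every $\Phi\geq0$ satisfies
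\begin{equation}\label{eq:fubini}
\int_{\Omega_\Lambda}\Phi\,d\nu_i\leq C\int_{\Omega_{\Lambda+1}}\Big(\fint_{B_{\sqrt t}(x)}\Phi(\cdot,t)\Big)d\nu_i.
\end{equation}

The spaces $M_{x,t}$ lie in a compact metrizable set $\mathcal X$ of normalized pointed $\RCD(0,n)$ spaces, which we take to be closed under rescaling by factors at least one and under change of base point. Let $\mathfrak d$ be the distance in $\mathcal X$ to the set of Euclidean spaces. For a space in $\mathcal X$, let $\mathfrak d_j$ be the average, over $y$ in its unit ball, of $\mathfrak d$ evaluated on the space rescaled by $2^j$ and based at $y$. Each $\mathfrak d_j$ is continuous on $\mathcal X$. Almost every point of an $\RCD(0,n)$ space has a unique Euclidean measured tangent \cite{MN}, so $\mathfrak d_j\to0$ pointwise and boundedly.

Push $\nu_i$ forward to $\mathcal X$ and pass to a weak limit $\nu_\infty$. For fixed $j$, \eqref{eq:slow} shows that $\nu_i$ is asymptotically invariant under $t\mapsto4^{-j}t$. Together with \eqref{eq:fubini}, this gives
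\[ \int_{\Omega_\Lambda}\mathfrak d(M_{x,t})\,d\nu_i\leq\int_{\Omega_\Lambda}\mathfrak d(M_{x,4^{-j}t})\,d\nu_i+o(1)\leq C\int\mathfrak d_j(M_{x,t})\,d\nu_i+o(1). \]
Letting $i$, then $j$, then $\Lambda$ tend to infinity, we get $\int\mathfrak d\,d\nu_\infty=0$. Hence $\mathfrak d(M_{x,t})\to0$ in $\nu_i$-measure. Both conclusions now follow from Lemma \ref{lem:euclid}, using \eqref{eq:fubini} with $\Phi=E^2$ for the first.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:heat}]
Put $\gamma=\eps/8$ and $\eps_1=\eps/(2n+2)$. Choose $\eta$ by Lemma \ref{lem:most} with $\alpha=\gamma\eps_1^2$. We take $t_1=c_0T$ in case (1) and $t_1=c_0r_0^2$ in case (2), where $r_0^2\leq T\leq r_1^2$. In both cases $\lambda t_1^{\gamma/2}\leq\lambda_0$.

On $\{u<1\}$ we have $w\leq\frac\eta2(e\lambda t^{\gamma/2})^\eta$. Hence $\nu\{u<1\}\leq(e\lambda_0)^\eta/2\gamma$, which is at most $1$ for $\lambda_0$ small. By \eqref{eq:theta}, $\nu\{m\geq\frac12\}\leq2$. Lemma \ref{lem:most} covers the remaining set, so
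\begin{equation}\label{eq:N}
\int N\,d\mu\leq4.
\end{equation}

Replace $\mathcal B(z,t)$ by the nearest non-negative tensor of trace $m(z,t)$, and let $\bar B(z)$ be the integral of the result against $w\,dt/2t$ over $(0,t_1]$. Then
\[ \bar B\geq0,\qquad|\bar B|\leq\tr\bar B=\theta-\gamma N\leq1. \]
By Cauchy--Schwarz and \eqref{eq:theta}, the error made in this replacement satisfies
\[ \Big\|\int_0^{t_1}E\,w\,\frac{dt}{2t}\Big\|^2\leq\frac1\gamma\int E^2\,d\nu\leq\eps_1^2. \]
We now integrate Lemma \ref{lem:variation} in $t$. This is justified by Fubini's theorem after integration in $T$, in view of \eqref{eq:entropy} and \eqref{eq:theta}. Writing $\Phi(T)=\int F_{t_1}\,d\mu$, we obtain
\[ \Big|2T\Phi'(T)-\int\big(\langle A,\bar B\rangle+\iota(1-\theta)\big)d\mu\Big|\leq\eps_1\|A\| \]
for almost every $T$. Here $\iota=1$ in case (1) and $\iota=0$ in case (2); the term $1-\theta$ is $2t_1\partial_{t_1}F_{t_1}$. By \eqref{eq:entropy}, the integral of $\eps_1\|A\|$ against $dT/2T$ is at most $\eps S/2+C$.

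In case (1), we have pointwise
\[ \langle A,\bar B\rangle+1-\theta=1+\langle A-g,\bar B\rangle-\gamma N\geq\tfrac12-\tfrac12|A-g|^2-\gamma N=\tr A-\tfrac12|A|^2-\tfrac{n-1}2-\gamma N. \]
So \eqref{eq:entropy} and \eqref{eq:N} give $\Phi(r_1^2)-\Phi(r_0^2)\geq\frac12Q-(\frac{n-1}2+\eps)S-C$.

In case (2), we have $\langle A,\bar B\rangle\leq\frac12|A|^2+\frac12$, so $\Phi(r_1^2)-\Phi(r_0^2)\leq\frac12Q+(\frac12+\eps)S+C$.

Finally, replacing $s$ by $\sqrt{c_0}\,s$ changes $\log\rho_\lambda(x,s)$ by a bounded amount. The proposition now follows from \eqref{eq:compare}.
\end{proof}

\end{document}
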